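\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Qtr}{\QQ^{\mathrm{tr}}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\Md}{\mathcal{M}_d}
\newcommand{\hcrit}{\hat h_{\mathrm{crit}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Multipliers and fields of definition of PCF maps]{Multipliers and fields of definition of post-critically finite maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

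\begin{abstract}
Benedetto, Ingram, Jones, and Levy proved that, flexible Latt\`es maps aside, only finitely many conjugacy classes of post-critically finite (PCF) rational functions of a given degree are defined over number fields of bounded degree. We strengthen this in two ways. The degree of the field may be measured over the field of all totally real numbers, or over the maximal abelian extension of any number field. Moreover, it is enough to bound the degree of a single multiplier of given period, provided that this multiplier avoids a fixed finite set. In particular, only finitely many of these classes are defined over CM fields. The main step is to show that an algebraic relation between varying PCF maps forces two of them to be intertwined.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $f\in\CC(z)$ be a rational function of degree $d\geq 2$. One calls $f$ \emph{post-critically finite} (PCF) when each of its critical points is preperiodic. In the moduli space $\Md$ of rational functions of degree $d$, the PCF maps consist of the flexible Latt\`es maps and of countably many further points, all algebraic by Thurston's rigidity theorem. Benedetto, Ingram, Jones, and Levy \cite[Theorem~1.1]{bijl} showed that these further points have bounded height, and hence that only finitely many of them have bounded degree over $\QQ$.

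This article concerns finiteness statements that a height bound cannot supply. Let $\Qtr$ be the field of all totally real algebraic numbers, and let $\Kab$ be the maximal abelian extension of a number field $K$. Both fields contain infinite sets of bounded height. Our main result is the following.

\begin{theorem}\label{th:main}
Let $d\geq 2$ and $B\geq 1$, and let $\mathcal F$ be either $\Qtr$ or $\Kab$ for a number field $K$.
\begin{enumerate}
\item[(a)] Up to conjugacy, only finitely many PCF rational functions of degree $d$, other than flexible Latt\`es maps, can be defined over an extension of $\mathcal F$ of degree at most $B$.
\item[(b)] For each $n\geq 1$ there is a finite set $E_{d,n}\subseteq\Qbar$, independent of $\mathcal F$ and $B$, with the following property. Up to conjugacy, only finitely many PCF rational functions of degree $d$ have an $n$-cycle whose multiplier $\lambda$ satisfies $\lambda\notin E_{d,n}$ and $[\mathcal F(\lambda):\mathcal F]\leq B$.
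\end{enumerate}
\end{theorem}

Part~(a) with $\QQ$ in place of $\mathcal F$ is the finiteness theorem of \cite{bijl}. Part~(b) says more than that theorem even over $\QQ$, since it makes no assumption on the field of definition. The set $E_{d,n}$ cannot be omitted; see Section~\ref{sec:sharp}.

PCF maps are often compared to elliptic curves with complex multiplication, and Theorem~\ref{th:main} marks a limit of that comparison: if $K$ is imaginary quadratic, then $\Kab$ contains infinitely many singular moduli. Since every CM field lies in $\Qtr(\sqrt{-1})$, part~(a) also gives finiteness over all CM fields at once.

Earlier results over such fields concern polynomials. In the families $z^d+c$, Noytaptim and Petsche \cite{np} found the totally real PCF parameters, and Sano \cite{sano} found those in CM fields. Zhang \cite{zhang} proved that only finitely many classes of PCF polynomials of degree $d$ are $\Kab$-rational, and conjectured the same for rational functions; for cyclotomic extensions see also Ingram and Mello \cite{im}. Abelian points of small height for one fixed map are treated by Ji, Song, and Xie \cite{jsx} and by Ferraguti and Pagano \cite{fp}.

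Our proofs apply to other quantities than multipliers, and to maps that are only close to being PCF. An \emph{invariant} is a monic polynomial $\Phi$ in one variable whose coefficients are regular functions on $\Md$ defined over $\QQ$. Its \emph{values} at $f$ are the roots of the specialized polynomial $\Phi_f$. Every $u\in\QQ[\Md]$ gives an invariant with the single value $u(f)$, and the multipliers of the fixed points of $f^n$ are the values of an invariant \cite[Section~4.5]{ads}. The \emph{critical height} $\hcrit(f)$ is the sum of the canonical heights $\hat h_f(c)$ of the $2d-2$ critical points; it vanishes exactly when $f$ is PCF. Let $U\subseteq\Md$ be the complement of the flexible Latt\`es locus, and put
\[U_\epsilon=\{f\in U(\Qbar):\hcrit(f)<\epsilon\}.\]
Finally, two maps $f,g$ of degree $d$ are \emph{intertwined} if $f\times g$ has an irreducible periodic curve in $\PP^1\times\PP^1$ that is not a horizontal or vertical line.

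The argument of \cite{bijl} recovers a map, up to finitely many choices, from all of its multipliers up to some large period. For PCF maps one multiplier is almost always enough.

\begin{theorem}\label{th:fibres}
There is an integer $M=M(d)$ such that, for every invariant $\Phi$, there are $\epsilon>0$ and a finite set $E\subseteq\Qbar$ with the following property. If $y\notin E$, then $y$ is a value of $\Phi$ at no more than $M$ points of $U_\epsilon$, and any two of these points are intertwined.
\end{theorem}

In particular, $[\QQ(f):\QQ]\leq M[\QQ(y):\QQ]$ for such a value $y$ at $f$, where $\QQ(f)$ is the field of moduli. Also, for all but finitely many $\lambda$, the hypersurface $\mathrm{Per}_n(\lambda)\subseteq\Md$ of maps with an $n$-cycle of multiplier $\lambda$ contains at most $M$ PCF points. This should be compared with DeMarco's conjecture on the curves $\mathrm{Per}_n(\lambda)\subseteq\mathcal M_2$, recalled in \cite{bijl} and proved for $n=1$ in \cite{dwy}.

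The next result restricts the values themselves.

\begin{theorem}\label{th:values}
Let $\Phi$ be an invariant, let $B\geq1$, and let $S$ be one of the following sets:
\begin{enumerate}
\item[(a)] the numbers of degree at most $B$ over some number field $L$ having at least $[L:\QQ]/B$ real embeddings;
\item[(b)] the numbers of degree at most $B$ over $\Kab$, for a fixed number field $K$.
\end{enumerate}
Then for some $\epsilon>0$, only finitely many elements of $S$ are values of $\Phi$ on $U_\epsilon$.
\end{theorem}

Thus the proportion of real conjugates tends to $0$ along any sequence of distinct multipliers of $n$-cycles of PCF maps of degree $d$. Applying the theorem to coordinates on $\Md$ gives a gap for the critical height.

\begin{cor}\label{cor:gap}
With $\mathcal F$ and $B$ as in Theorem~\ref{th:main}, there is an $\epsilon>0$ such that the points of $U_\epsilon$ of degree at most $B$ over $\mathcal F$ are finite in number and are all PCF.
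\end{cor}

The case $\mathcal F=\Kab$, $B=1$ contains the conjectures in \cite[Section~1.6]{zhang}. For the Weil height there is no such gap on $\Qtr(\sqrt{-1})$, by \cite{an}.

All of these results come from the following description of algebraic relations between maps of small critical height.

\begin{theorem}\label{th:product}
Let $W\subseteq U^r$ be an irreducible closed subvariety over $\Qbar$, and let $V_i\subseteq U$ be the closure of its $i$th projection. Suppose that each $V_i$ has positive dimension, and that $W\cap U_\epsilon^r$ is Zariski dense in $W$ for every $\epsilon>0$. Then either $W=V_1\times\dots\times V_r$, or there are $i\neq j$ such that $f_i$ and $f_j$ are intertwined for all $(f_1,\dots,f_r)$ in a dense Zariski open subset of $W$.
\end{theorem}

This is a statement of dynamical Andr\'e--Oort type, in the sense of Baker and DeMarco \cite{bd}, although it does not classify the $V_i$. The closest earlier results that I know are those on one-parameter families by Ghioca, Krieger, Nguyen, and Ye \cite{gkny}, Favre and Gauthier \cite{fg}, and Ji and Xie \cite{jxdao}, and that of DeMarco and Mavraki \cite{dm} on tuples of quadratic polynomials. As in those works, arithmetic equidistribution produces an identity between bifurcation measures. We show that such an identity passes to suitable hypersurfaces, and so eventually to a disk. There Zalcman's lemma turns it into a local isomorphism between two Julia sets.

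The article is arranged as follows. Section~\ref{sec:moduli} gives background on $\Md$, bounds the complexity of intertwinings, and deduces Theorem~\ref{th:fibres} from a reformulation of Theorem~\ref{th:product}. It also derives Theorem~\ref{th:main} from Theorems~\ref{th:fibres} and~\ref{th:values}. Section~\ref{sec:currents} collects the analytic tools, and Section~\ref{sec:proof} proves Theorem~\ref{th:product}. The two cases of Theorem~\ref{th:values} occupy Sections~\ref{sec:real} and~\ref{sec:abelian}. Section~\ref{sec:sharp} discusses sharpness.

\section{Background on the moduli space and intertwined maps}\label{sec:moduli}

Fix $d\geq2$. We view $\Qbar$ as a subfield of $\CC$ and write $G_K=\Gal(\Qbar/K)$. The space $\Md$ is an affine variety over $\QQ$, whose points over an algebraically closed field of characteristic zero are the conjugacy classes of maps of degree $d$ \cite[Section~4.4]{ads}. The flexible Latt\`es locus is Zariski closed, and the multipliers of a given period take finitely many values on it. We use three known facts about its complement $U$.

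\begin{theorem}\label{th:known}
\begin{enumerate}
\item[(a)] {\rm(Thurston \cite{dh})} For each $\ell$, only finitely many points of $U(\CC)$ have all critical orbits of size at most $\ell$, and these points are algebraic.
\item[(b)] {\rm(McMullen \cite{mcmullen})} For some $n_0$, the multipliers of the fixed points of $f,\dots,f^{n_0}$ determine $f\in U(\CC)$ up to finitely many choices.
\item[(c)] {\rm(Ingram \cite{ingram})} For each $u\in\QQ[\Md]$, the Weil height $h(u(f))$ is bounded for $f\in U_1$.
\end{enumerate}
\end{theorem}

We also need the following consequence of \cite[Theorem~1.1]{pakovich}.

\begin{theorem}[\textbf{Pakovich}]\label{th:pak}
Let $\psi\in\CC(z)$ have degree $D\geq2$ and not be PCF. If $A$ is a nonconstant rational function with $A\circ\psi=F\circ A$ for some $F\in\CC(z)$, then $A=A_0\circ\psi^j$, where $j\geq0$ and $\deg A_0$ is bounded in terms of $D$.
\end{theorem}

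Note that then $A_0\circ\psi=F\circ A_0$. Let $N$ be a bound for $\deg A_0$ that is valid for all $D\leq d^{2d-2}$.

\begin{defn}
Two maps $f,g$ of degree $d$ are \emph{linked} if there are an integer $1\leq k\leq 2d-2$, a rational function $\psi$ of degree $d^k$, and nonconstant rational functions $A_1,A_2$ of degree at most $N$, such that
\begin{equation}\label{eq:link}
A_1\circ\psi=f^k\circ A_1\quad\text{and}\quad A_2\circ\psi=g^k\circ A_2.
\end{equation}
\end{defn}

Linked maps are intertwined, by the image of $(A_1,A_2)$. By Chevalley's theorem, the linked pairs form a symmetric constructible subset of $\Md\times\Md$ defined over $\QQ$.

\begin{lemma}\label{lem:finite}
There is an integer $M=M(d)$ such that each $f\in\Md(\CC)$ is linked to at most $M$ points of $U(\CC)$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:link} holds, and let $y$ be a fixed point of $g^n$ with multiplier $\lambda$. The map $\psi^n$ sends $A_2^{-1}(y)$ to itself, so some $t\in A_2^{-1}(y)$ is fixed by $\psi^{nj}$ with $1\leq j\leq N$, say with multiplier $\theta$. Let $e_1,e_2\leq N$ be the local degrees of $A_1,A_2$ at $t$. Comparing leading terms at $t$ shows that $\lambda^{kj}=\theta^{e_2}$, and that $\theta^{e_1}$ is the multiplier of a fixed point of $f^{knj}$. Given $f$ and $n$, this leaves finitely many possibilities for $\lambda$. By Theorem~\ref{th:known}(b) there are finitely many possibilities for $g\in U(\CC)$. Finally, if a constructible relation has finite fibers, then their size is bounded.
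\end{proof}

For polynomials, uniform finiteness of intertwined classes is due to Favre and Gauthier \cite[Theorem~3.46]{fg}, and periods of curves for rational maps are studied by Pakovich in \cite{pakperiods}. We only need maps with an infinite critical orbit, for which there is a direct argument.

\begin{lemma}\label{lem:linked}
If $f,g\in\CC(z)$ are intertwined maps of degree $d$, and $f$ is not PCF, then $f$ and $g$ are linked.
\end{lemma}

\begin{proof}
Let $C$ be a periodic curve as in the definition, of exact period $k$, and put $C_i=(f\times g)^i(C)$. On the normalization $\widetilde C$ we obtain projections $A_1,A_2$ and a self-map $\psi$ of degree $D=d^k$ satisfying \eqref{eq:link}.

Let $t\in\widetilde C$ have infinite forward orbit, and let $O$ be its grand orbit. Set $\chi(t')=D^{b-a}$ if $\psi^a(t')=\psi^b(t)$, and $\chi=0$ off $O$. This is well defined because $t$ is not preperiodic. Extend $\chi$ linearly to divisors. Since $\chi\circ\psi=D\chi$ on points, we have $\chi(\psi^*Z)=\chi(Z)$ for every divisor $Z$. The chain rule gives the identity of ramification divisors
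\[R_\psi+\psi^*R_{A_1}=R_{A_1}+A_1^*R_{f^k},\]
and similarly for $A_2$. Hence
\begin{equation}\label{eq:ram}
\chi(A_1^*R_{f^k})=\chi(R_\psi)=\chi(A_2^*R_{g^k}).
\end{equation}

Let $c$ be a critical point of $f$ with infinite orbit. For $0\leq i<k$, choose $t_i\in\widetilde C$ with $f^i(A_1(t_i))=c$. Then $A_1(t_i)$ is critical for $f^k$, so the numbers in \eqref{eq:ram} are positive for $t=t_i$. It follows first that $\psi$ has a critical point with infinite orbit, so that $\widetilde C\cong\PP^1$ by Riemann--Hurwitz, and $\psi$ is not PCF. It follows also that $y_i=g^i(A_2(t_i))$ lies in the grand orbit under $g$ of a critical point of $g$. Note that $(c,y_i)\in C_i$.

Suppose that $k>2d-2$. Then $g^a(y_i)=g^b(y_j)$ for some $i\neq j$ and $a\geq b\geq0$. The irreducible curves $(\mathrm{id}\times g^{a-b})(C_{i+b})$ and $C_{j+b}$ are invariant under $(f\times g)^k$, and both contain the point $(f^b(c),g^b(y_j))$, whose orbit is infinite. So they are equal. Now consider the ratio of the degree of the second projection of a curve to the degree of the first. It is preserved by $f\times g$, and multiplied by $d$ under $\mathrm{id}\times g$. Therefore $a=b$ and $C_{i+b}=C_{j+b}$, which contradicts the choice of $k$.

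Thus $k\leq2d-2$. Theorem~\ref{th:pak} allows us to replace $A_1$ and $A_2$ by maps of degree at most $N$.
\end{proof}

To avoid passing repeatedly to subsequences, fix a non-principal ultrafilter on $\NN$. The words ``almost all $n$'', and limits in $n$, refer to this ultrafilter. Let $\Omega$ be the corresponding ultrapower of $\Qbar$. It is an algebraically closed field containing $\Qbar$, whose elements are sequences $y=(y^{(n)})$ of algebraic numbers, two sequences being identified if they agree for almost all $n$. A sequence of distinct numbers is transcendental over $\Qbar$. More generally, a point with coordinates in $\Omega$ lies in a given constructible set over $\Qbar$ exactly when almost all of its terms do.

We call $f\in U(\Omega)$ \emph{small} if $f\notin U(\Qbar)$ and $\lim_n\hcrit(f^{(n)})=0$. By Lemma~\ref{lem:finite}, a small point $f$ is linked to at most $M$ small points, and each of them is algebraic over $\Qbar(f)$. In Section~\ref{sec:proof} we prove the following statement, in which transcendence degrees are taken over $\Qbar$.

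\begin{theorem}\label{th:indep}
If $f_1,\dots,f_r$ are small points, no two of which are linked, then
\[\trdeg\Qbar(f_1,\dots,f_r)=\sum_{i=1}^r\trdeg\Qbar(f_i).\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:product}]
Since $W$ has countably many proper closed subsets over $\Qbar$, we can choose points of $W\cap U_{1/n}^r$ that eventually leave each of them. They define a tuple of small points which is a generic point of $W$. If $W$ is not the product of the $V_i$, then two of these small points are linked. Being linked is a constructible condition, so it holds on a dense open subset of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fibres}]
By Lemma~\ref{lem:finite}, it suffices to find $\epsilon$ and $E$ such that any two points of $U_\epsilon$ with a common value outside $E$ are linked. If this is impossible, there are distinct numbers $y^{(n)}$, and points $f^{(n)},g^{(n)}\in U_{1/n}$ that are not linked, such that $y^{(n)}$ is a value at both. Then $y\in\Omega$ is transcendental, and it is algebraic over both $\Qbar(f)$ and $\Qbar(g)$. So $f$ and $g$ are small points which are not linked, and for which the equality in Theorem~\ref{th:indep} fails.
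\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:gap}]
Apply Theorem~\ref{th:values} to a finite set of generators of $\QQ[\Md]$. For some $\epsilon>0$, each generator takes finitely many values at the points of $U_\epsilon$ of degree at most $B$ over $\mathcal F$. These points are therefore finite in number, and after decreasing $\epsilon$ they are all PCF. This proves the corollary and Theorem~\ref{th:main}(a).

For part~(b), let $\Phi$ be the invariant given by the fixed point multipliers of $f^n$. Let $E_{d,n}$ consist of the set $E$ of Theorem~\ref{th:fibres} and the values of $\Phi$ at flexible Latt\`es maps. Theorem~\ref{th:values} leaves finitely many possibilities for $\lambda$, and each occurs for at most $M$ classes.
\end{proof}

\section{Background on bifurcation currents and equidistribution}\label{sec:currents}

Let $X$ be a complex manifold. By a \emph{$k$-fold product} on $X$ we mean a wedge product of $k$ closed positive $(1,1)$-currents with continuous local potentials. Such products can be pulled back by holomorphic maps, and in particular restricted to submanifolds. We use the following standard properties of a $k$-fold product $R$; see \cite[Chapter~III]{demailly}.
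\begin{enumerate}
\item[(P1)] The current $R\wedge S$ depends continuously on the closed positive current $S$, and $R$ is continuous under locally uniform convergence of the potentials.
\item[(P2)] If $Z$ is an analytic set of pure dimension $k$, then the measure $R\wedge[Z]$ gives no mass to analytic sets of smaller dimension.
\item[(P3)] If $\pi:X\to Y$ is a submersion with fibers of dimension $k$, and $\nu$ is a $(\dim Y)$-fold product on $Y$, then $\pi^*\nu\wedge R=\int_Y R|_{\pi^{-1}(y)}\,d\nu(y)$.
\end{enumerate}

A \emph{marked point} $(f,a)$ on $X$ is a holomorphic family $(f_t)_{t\in X}$ of maps of degree $d$ together with a holomorphic map $a:X\to\PP^1$. We write $f^\ell a$ for the map $t\mapsto f_t^\ell(a(t))$. Let $\omega$ be the Fubini--Study form of mass one, and let $\dist\leq 1$ be the chordal metric. The Green current of the family is a closed positive current $\widehat T_f=\omega+dd^cG$ on $X\times\PP^1$, with $G$ continuous. Its restriction to $\{t\}\times\PP^1$ is the measure of maximal entropy $\mu_{f_t}$, which is ergodic, has no atoms, and has the Julia set $J(f_t)$ as its support.

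The \emph{bifurcation current} $T_a$ is the pull-back of $\widehat T_f$ by $t\mapsto(t,a(t))$; see \cite{demarco}. It satisfies $T_{f^\ell a}=d^\ell T_a$, and hence $d^{-\ell}(f^\ell a)^*\omega\to T_a$. In particular, $T_a$ vanishes on any open set on which a subsequence of $(f^\ell a)$ converges locally uniformly.

The following form of McMullen's theorem is \cite[Lemma~6.8]{gov}.

\begin{theorem}[\textbf{Gauthier--Okuyama--Vigny}]\label{th:gov}
Let $Y$ be a smooth quasi-projective complex variety of dimension $k$, carrying an algebraic family of maps of degree $d$ with marked critical points $c_1,\dots,c_{2d-2}$. If the induced map $Y\to\Md$ has finite fibers and image in $U$, then $(\sum_jT_{c_j})^k\neq0$.
\end{theorem}

We also need the local rigidity of Julia sets.

\begin{theorem}[\textbf{Dujardin--Favre--Gauthier, Ji--Xie}]\label{th:rigid}
Let $f,g\in\CC(z)$ have degree $d$, and suppose that neither is PCF. If $\phi$ is an injective holomorphic map on a disk meeting $J(f)$, and $\phi^*\mu_g$ is a positive constant multiple of $\mu_f$ on that disk, then $f$ and $g$ are intertwined.
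\end{theorem}

This is proved in \cite{dfg} when $\phi$ sends some repelling periodic point to a preperiodic point, and in \cite{jxlocal} without that condition. The conclusion there is that the graph of $\phi$ lies in an algebraic curve which is preperiodic under $f^a\times g^b$ for some $a,b\geq1$. The ratio of degrees used in Lemma~\ref{lem:linked} shows that $a=b$.

We now return to $\Omega$. A \emph{list} $\xi$ is a finite sequence of pairs $(F,a)$, where $F\in\Omega(z)$ has degree $d$, $a\in\PP^1(\Omega)$, and $\lim_n\hat h_{F^{(n)}}(a^{(n)})=0$. A \emph{model} of $\xi$ is a smooth quasi-projective variety $X$ over $\Qbar$ with function field $\Qbar(\xi)$, so small that every pair spreads out to a marked point on $X$. For almost all $n$, the term $\xi^{(n)}$ is a point of $X(\Qbar)$, and any given proper closed subset misses $\xi^{(n)}$ for almost all $n$.

Given a small point $f$, choose a representative $F$ with coefficients algebraic over $\Qbar(f)$. The $2d-2$ pairs $(F,c)$, with $c$ a critical point, form a \emph{critical list} of $f$.

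\begin{lemma}\label{lem:nonzero}
Let $f_1,\dots,f_r$ be small points, and let $X$ be a model of the concatenation of their critical lists. Let $\Theta_i$ be the sum of the bifurcation currents of the critical points of $f_i$, and let $k_i$ be the transcendence degree of $\Qbar(f_1,\dots,f_i)$ over $\Qbar(f_1,\dots,f_{i-1})$. Then $\Theta_1^{k_1}\wedge\dots\wedge\Theta_r^{k_r}$ is a nonzero measure on $X(\CC)$.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. By (P2), the choice of model does not matter. So we may assume that there is a smooth dominant morphism $X\to X'$, where $X'$ is a model for $f_1,\dots,f_{r-1}$, and that $f_r$ maps each fiber to $U$ with finite fibers. By Theorem~\ref{th:gov}, the measure $\Theta_r^{k_r}$ is nonzero on every nonempty fiber. The claim follows from (P2), (P3), and the inductive hypothesis.
\end{proof}

\begin{lemma}\label{lem:equi}
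Let $\xi$ be a list with a model $X$ of dimension $m\geq1$, and let $T_1,\dots,T_s$ be the bifurcation currents of its pairs. Suppose that the set $\mathcal A$ of multi-indices $\alpha$ with $|\alpha|=m$ and $T^\alpha\neq0$ is nonempty. Let $K\ni\sqrt{-1}$ be a number field over which $X$ and the marked points are defined.
\begin{enumerate}
\item[(a)] For each place $v$ of $K$, the uniform measures on the orbits $G_K\xi^{(n)}$ converge, against bounded continuous functions, to a probability measure on the Berkovich space $X_v^{\mathrm{an}}$. The limit depends only on $v$, $X$, and the marked points.
\item[(b)] Let $\mu_X$ be the limit on $X(\CC)$. Then $T^\alpha$ is a positive multiple of $\mu_X$ for every $\alpha\in\mathcal A$.
\item[(c)] Any two elements of $\mathcal A$ are joined by a chain in $\mathcal A$, each step of which replaces one factor of $T^\alpha$ by another.
\end{enumerate}
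\end{lemma}

\begin{proof}
We use the following results of Yuan and Zhang \cite[Sections~5.3, 5.4, and~6.1]{yz}. Each marked point $(F,a)$ defines a nef adelic line bundle on $X$, with height function $t\mapsto\hat h_{F_t}(a(t))$ and curvature $T_a$. For any nef adelic line bundle $\overline L$, the measure $c_1(\overline L)_v^m$ has total mass equal to the geometric degree $(L^m)$. If $(L^m)>0$, then the Galois orbits of any generic sequence with $h_{\overline L}\to0$ converge weakly to $c_1(\overline L)_v^m/(L^m)$.

Let $\overline L_1,\dots,\overline L_s$ be the bundles of our marked points. For a vector $w$ of positive integers, put $\overline L=\sum w_j\overline L_j$ and $P(w)=(L^m)$. Then $P(w)>0$ because $\mathcal A$ is nonempty. Every set in the ultrafilter contains a subsequence along which $\xi^{(n)}$ is generic and $h_{\overline L}\to0$. The orbits therefore converge along the ultrafilter. Since no mass is lost, this proves~(a). It also gives $(\sum w_jT_j)^m=P(w)\mu_X$ for all $w$, and comparing coefficients proves~(b).

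In particular, $\mathcal A$ is the support of the polynomial $P$. By the definition of nef adelic line bundles, $P$ is a limit of volume polynomials of nef $\QQ$-divisors on projective varieties of dimension $m$. Br\"and\'en and Huh \cite[Theorems~2.25 and~4.6]{bh} show that such limits are Lorentzian, and so have M-convex support. This means that if $\alpha,\beta\in\mathcal A$ and $\alpha_i>\beta_i$, then there is a $j$ with $\alpha_j<\beta_j$ and $\alpha-e_i+e_j\in\mathcal A$. Iterating gives~(c).
\end{proof}

\section{Proof of Theorem~\ref{th:indep}}\label{sec:proof}

Lemma~\ref{lem:equi} will provide an identity between two measures that have all but one of their factors in common. The first lemma removes a common factor by passing to a hypersurface. The use of a moving Cantor set to find the hypersurface is adapted from Dujardin \cite{dujardin}. The rescaling near it is that of Tan Lei \cite{tan} and of Buff and Epstein \cite{be}, performed in one variable only.

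\begin{lemma}\label{lem:slice}
Let $(f,c)$ be a marked point on a complex manifold $X$ of dimension $m\geq2$, and let $R,R'$ be $(m-1)$-fold products with $R\wedge T_c=R'\wedge T_c\neq0$. Then there is a smooth locally closed hypersurface $H\subseteq X$ with $R|_H=R'|_H\neq0$.
\end{lemma}

\begin{proof}
Fix $t_0$ in the support of $R\wedge T_c$. Like every rational map of degree at least two, $f_{t_0}$ has a horseshoe: some iterate has two inverse branches on a disk, whose images lie in disjoint compact subsets of that disk. Replace $X$ by a small ball about $t_0$ on which these branches persist. Each itinerary $\theta\in\{0,1\}^{\NN}$ determines a point $\beta_\theta(t)$ of the disk, holomorphic in $t$ and continuous in $\theta$. It is a repelling periodic point when $\theta$ is periodic.

Since the maps $f_t$ are uniformly Lipschitz, there is an $\eta\in(0,1)$ such that, for all $t$, $z$, and $j\geq1$, the itineraries with $\dist(z,\beta_\theta(t))<\eta^j$ agree in their first $j$ letters. They thus have mass at most $2^{-j}$ for the uniform Bernoulli measure $d\theta$. Consequently $\int\log\dist(z,\beta_\theta(t))\,d\theta$ is bounded.

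We never have $f^\ell c\equiv\beta_\theta$, for then a subsequence of the iterates of $c$ would stay in the disk, forcing $T_c=0$. So the equation $f^\ell c=\beta_\theta$ defines a divisor $H_{\ell,\theta}$, whose current of integration is continuous in $\theta$. The Poincar\'e--Lelong formula reads
\[[H_{\ell,\theta}]=dd^c\log\dist(f^\ell c,\beta_\theta)+(f^\ell c)^*\omega+\beta_\theta^*\omega.\]
Hence $d^{-\ell}\int[H_{\ell,\theta}]\,d\theta\to T_c$. By (P1), we have $R\wedge[H_{\ell,\theta}]\neq0$ for some $\ell$ and $\theta$, and by continuity we may take $\theta$ periodic. By (P2), the support of this measure contains a smooth point of the reduced hypersurface $H$ underlying $H_{\ell,\theta}$. From now on we work near that point, so that $H$ is smooth and $R|_H\neq0$.

Let $k$ be the period of $\beta_\theta$, as a point of the family, and let $\lambda(t)$ be the multiplier of $f_t^k$ there, so that $|\lambda|>1$. Let $\Psi_t:\CC\to\PP^1$ be a Poincar\'e function depending holomorphically on $t$. Thus $\Psi_t$ is injective near $0$, and
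\[\Psi_t(0)=\beta_\theta(t),\qquad f_t^k(\Psi_t(\zeta))=\Psi_t(\lambda(t)\zeta).\]
We can choose local coordinates $t=(s,x)$, with $H=\{x=0\}$, in which $f^\ell c(t)=\Psi_t(x^e)$ for some $e\geq1$. Define
\[r_j(s,\zeta)=(s,\lambda(s,0)^{-j}\zeta).\]
On compact subsets of $H\times\CC$, these maps converge exponentially fast to the projection to $H$. Therefore $(\lambda\circ r_j/\lambda(s,0))^{ej}\to1$, and
\[(f^{\ell+kej}c)\circ r_j(s,\zeta)=\Psi_{r_j(s,\zeta)}\left(\Big(\frac{\lambda(r_j(s,\zeta))}{\lambda(s,0)}\Big)^{ej}\zeta^e\right)\longrightarrow P_s(\zeta):=\Psi_{(s,0)}(\zeta^e)\]
locally uniformly. By (P1) and (P3),
\[d^{\ell+kej}\,r_j^*(R\wedge T_c)\longrightarrow\int_H\big(\delta_s\otimes P_s^*\mu_{f_{(s,0)}}\big)\,d(R|_H)(s),\]
and the same holds with $R'$ in place of $R$. The two limits are equal. The measures $P_s^*\mu_{f_{(s,0)}}$ are nonzero and continuous in $s$, so $R|_H=R'|_H$.
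\end{proof}

Passing from proportional bifurcation measures on a curve to local symmetries of Julia sets is the strategy of \cite{fg} and \cite{jxdao}. We need only a weak form of it, for which Zalcman's lemma \cite{zalcman} suffices.

\begin{lemma}\label{lem:disk}
Let $(f,a)$ and $(g,b)$ be marked critical points on a disk, with $T_a=\gamma T_b\neq0$ for some $\gamma>0$. Then $f_t$ and $g_t$ are linked for some $t$.
\end{lemma}

\begin{proof}
The measure $T_a$ has no atoms, so its support is uncountable. Neither marked point is identically preperiodic, so each is preperiodic at only countably many parameters. Choose $t$ in the support such that neither $f_t$ nor $g_t$ is PCF.

The sequence $(f^\ell a)$ is not normal at $t$. Zalcman's lemma gives integers $\ell_j$ and affine maps $r_j(\zeta)=t_j+\rho_j\zeta$, with $t_j\to t$ and $\rho_j\to0$, such that $P_j=(f^{\ell_j}a)\circ r_j$ converges locally uniformly to a nonconstant map $P:\CC\to\PP^1$. Put $Q_j=(g^{\ell_j}b)\circ r_j$. Then
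\begin{equation}\label{eq:rescaled}
\gamma\,(r_j,Q_j)^*\widehat T_g=d^{\ell_j}r_j^*T_a=(r_j,P_j)^*\widehat T_f\longrightarrow P^*\mu_{f_t}.
\end{equation}
The limit has no atoms, and it is nonzero because $P$ omits at most two values.

We claim that $(Q_j)$ is normal. If it is not normal at $\zeta_0$, then along a subsequence there are affine maps $r_j'$ tending to the constant $\zeta_0$ such that $Q_j\circ r_j'$ converges to a nonconstant map $\widetilde Q:\CC\to\PP^1$. The pull-backs by $r'_j$ of the measures in \eqref{eq:rescaled} then converge to $\gamma\widetilde Q^*\mu_{g_t}\neq0$. So the measures in \eqref{eq:rescaled} have mass bounded below on disks shrinking to $\zeta_0$. Their limit then has an atom at $\zeta_0$, a contradiction.

A limit $Q$ of a subsequence of $(Q_j)$ satisfies $\gamma Q^*\mu_{g_t}=P^*\mu_{f_t}$, and in particular is nonconstant. Near a point of the support of this measure which is critical for neither $P$ nor $Q$, the map $\phi=Q\circ P^{-1}$ satisfies the hypothesis of Theorem~\ref{th:rigid}. Hence $f_t$ and $g_t$ are intertwined, and they are linked by Lemma~\ref{lem:linked}.
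\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:indep}]
Use the notation of Lemma~\ref{lem:nonzero}, and put $m=\dim X=\sum k_i$. Suppose that the equality fails, so that $k_i<\trdeg\Qbar(f_i)$ for some $i$. Expanding the product in Lemma~\ref{lem:nonzero} gives a nonzero monomial $T^\alpha$ of degree $m$ with exactly $k_i$ factors belonging to $f_i$. Applying that lemma again, with $f_i$ placed first, gives one with $\trdeg\Qbar(f_i)$ such factors.

Join these monomials by a chain as in Lemma~\ref{lem:equi}(c). At some step a critical point $a$ of $f_i$ is exchanged with a critical point $b$ of some $f_j$, where $j\neq i$. By Lemma~\ref{lem:equi}(b), there are marked critical points $c_2,\dots,c_m$ and a constant $\gamma>0$ with
\[T_a\wedge T_{c_2}\wedge\dots\wedge T_{c_m}=\gamma\,T_b\wedge T_{c_2}\wedge\dots\wedge T_{c_m}\neq0.\]
By (P2), this remains true on any dense Zariski open subset $X_0\subseteq X$. Applying Lemma~\ref{lem:slice} $m-1$ times, we find a holomorphic disk in $X_0(\CC)$ on which $T_a=\gamma T_b\neq0$. By Lemma~\ref{lem:disk}, the $i$th and $j$th maps are linked at some point of $X_0(\CC)$.

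The constructible set of parameters at which these maps are linked is thus Zariski dense in $X$, so it contains the generic point. That is, $f_i$ and $f_j$ are linked, contrary to hypothesis.
\end{proof}

\section{Real conjugates}\label{sec:real}

To prove Theorem~\ref{th:values}(a), we show that many real conjugates would confine a Julia set to a circle. This is incompatible with the behavior of an infinite critical orbit of small height.

\begin{lemma}\label{lem:circle}
Let $F\in\CC(z)$ have degree $d$, and suppose that $\mu_F$ gives positive mass to $\{z:R(z,\bar z)=0\}$ for some nonzero polynomial $R$. Then every critical point $c$ of $F$ with infinite orbit satisfies $\dist(F^j(c),F^{j+2}(c))\to0$.
\end{lemma}

\begin{proof}
The image of $\mu_F$ under $z\mapsto(z,\bar z)$ is an ergodic measure for $F\times\overline F$ without atoms, and it gives positive mass to some irreducible algebraic curve. The forward images of this curve have at least the same mass, and distinct irreducible curves meet in null sets. So there are only finitely many images, and by ergodicity their union has full mass. Hence $J=J(F)$ lies in a real algebraic curve, and a nonempty relatively open subset of $J$ lies in a smooth arc. By a theorem of Bergweiler and Eremenko \cite{bereremenko} and of Eremenko and van Strien \cite{evs}, this implies that $J$ lies in a circle $C$. Since $F$ commutes on the infinite set $J$ with reflection in $C$, it does so everywhere, and $F(C)\subseteq C$.

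The Fatou set has one or two components, and $F^2$ maps each onto itself with degree greater than one. By the classification of invariant components, the iterates of $F^2$ converge on each component to a fixed point. This proves the lemma if $c\notin J$.

Suppose that $c\in J$. Every point of $J\setminus\{F(c)\}$ near $F(c)$ has at least two preimages near $c$, all on $C$. Near $c$, the map $F|_C$ is either injective or a fold. So there is an open arc $I\subseteq C\setminus J$ with endpoint $F(c)$. The Fatou set is then connected, and $F^j$ converges on it to a point $z_0$. The set $F^j(I)$ lies in a component $I_j$ of $C\setminus J$ with endpoint $F^{j+1}(c)$. As the orbit of $c$ is infinite, each component equals $I_j$ for at most two values of $j$. The lengths of the $I_j$ therefore tend to $0$, and $F^j(c)\to z_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:values}(a)]
Suppose that there are distinct $y^{(n)}\in S$ which are values of $\Phi$ at points $f^{(n)}\in U_{1/n}$, and let $L_n$ be a number field witnessing that $y^{(n)}\in S$. Then $f$ is small. Let $x$ be a critical list of $f$, with representative $F$. The coordinates of $x$ are algebraic over $\QQ(f)$. Hence, for almost all $n$, the degree of $x^{(n)}$ over $\QQ(f^{(n)})$ is at most a constant $e$, and $F^{(n)}$ has bounded height by Theorem~\ref{th:known}(c). By Theorem~\ref{th:known}(a), some critical point $c$ of $F$ has infinite orbit in $\PP^1(\Omega)$.

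We first show that complex conjugation often acts on $x^{(n)}$ in one and the same way. For $\iota\in G_\QQ$ define $\kappa_\iota(z)=\iota^{-1}(\overline{\iota z})$. The set of $\iota$ for which $\kappa_\iota$ fixes $L_n$ pointwise has Haar measure at least $1/B$. On this set, $\kappa_\iota y^{(n)}$ takes at most $B$ values. For almost all $n$ none of them lies in the finite set $E$ of Theorem~\ref{th:fibres}, so $\kappa_\iota f^{(n)}$ takes at most $BM$ values, and $\kappa_\iota x^{(n)}$ at most $BMe$. Thus there are $\tau_n\in G_\QQ$ such that
\begin{equation}\label{eq:conj}
\iota\tau_nx^{(n)}=\overline{\iota x^{(n)}}
\end{equation}
for all $\iota$ in a set of measure at least $\delta=1/(B^2Me)$. The sequence $(\tau_n)$ defines an automorphism $\tau$ of $\Omega$, and $\tau x$ is a critical list of the small point $\tau f$. Put $F'=\tau F$ and $\xi=(x,\tau x)$.

Next we choose integers $j_n$ so that the points $w^{(n)}=(F^{(n)})^{j_n}(c^{(n)})$ have canonical height tending to $0$, and $w$ is transcendental over $\Qbar(\xi)$. Enumerate the nonzero polynomials over the countable field $\Qbar(\xi)$, and fix sequences representing them. For each $\ell$, choose $j(\ell)$ such that $F^{j(\ell)}(c)$ is finite and is not a root of the first $\ell$ polynomials. Let $N_\ell$ be the set of $n\geq\ell$ for which the same is true of the $n$th terms and $d^{j(\ell)}\hcrit(f^{(n)})<1/\ell$. It contains almost all $n$. It then suffices to take $j_n=j(\ell)$, where $\ell$ is largest with $n\in N_\ell$.

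Put $w'=\tau w$. Equation \eqref{eq:conj} implies that $\iota w'^{(n)}=\overline{\iota w^{(n)}}$. Let $X$ be a model of $\xi$, defined with its marked points over a Galois number field $K\ni\sqrt{-1}$. On some coset $G_K\iota_0$, equation \eqref{eq:conj} holds with relative measure at least $\delta$ for almost all $n$. After applying $\iota_0$ to all of our data, we may assume that this coset is $G_K$. By Lemmas~\ref{lem:nonzero} and~\ref{lem:equi}, the orbits $G_K\xi^{(n)}$ converge to a measure $\mu_X$, which is a $(\dim X)$-fold product.

Suppose that $w'$ is transcendental over $\Qbar(\xi,w)$. Then $X\times\PP^1\times\PP^1$ is a model of the list obtained by appending $(F,w)$ and $(F',w')$ to $\xi$. By Lemma~\ref{lem:equi} and (P3), the orbits of this list converge to $\int(\delta_t\otimes\mu_{F_t}\otimes\mu_{F'_t})\,d\mu_X(t)$. That measure gives no mass to the closed set $\{(t,z,\bar z)\}$, while the orbits give it mass at least $\delta$. This is impossible.

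Hence $R(w,w')=0$ for some nonzero polynomial $R$ over $\Qbar(\xi)$. Multiplying $R$ by its conjugates over $K(X)$ and shrinking $X$, we may assume that its coefficients are regular functions over $K$, and that $R_t\neq0$ for all $t$. Now append only $(F,w)$ to $\xi$. The orbits converge to $\int(\delta_t\otimes\mu_{F_t})\,d\mu_X(t)$ on $X\times\PP^1$, and they give mass at least $\delta$ to the closed set where $R_t(z,\bar z)=0$ or $z=\infty$. So Lemma~\ref{lem:circle} applies to $F_t$ for a set of $t$ of positive measure. By (P2), the orbit of $c(t)$ is infinite for almost every $t$. Thus the nonnegative functions
\[\Delta_j=-\log\dist(F^jc,F^{j+2}c)\]
tend to infinity on a set of positive $\mu_X$-measure.

On the other hand, since the $F^{(n)}$ have bounded height, $|h-\hat h_{F^{(n)}}|$ is bounded by a constant $C$ for almost all $n$. Fix $j$. For almost all $n$, the $j$th and $(j+2)$nd iterates of $c^{(n)}$ are distinct and have Weil height at most $C+1$. By the product formula, the average of $\Delta_j$ over $G_K\xi^{(n)}$ is then at most $[K:\QQ](2C+2+\log2)$. By lower semicontinuity, $\int\Delta_j\,d\mu_X$ obeys the same bound, which does not depend on $j$. This contradicts Fatou's lemma.
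\end{proof}

\section{Abelian extensions}\label{sec:abelian}

Congruences in abelian extensions were used for height bounds by Amoroso, Dvornicich, and Zannier \cite{ad,az}. They are combined with equidistribution on a product in \cite{jsx}, and with the finiteness of intertwined classes in \cite{zhang}. We follow these ideas, with Theorem~\ref{th:indep} supplying the genericity needed for equidistribution. Split primes are handled as by Bombieri and Zannier \cite{bz}.

For a place $v$, put
\[\dist_v(x,y)=\frac{|x-y|_v}{\max\{1,|x|_v\}\max\{1,|y|_v\}},\]
where $|p|_v=1/p$ if $v$ lies above $p$.

\begin{lemma}\label{lem:cong}
Let $L/\QQ_p$ be a nontrivial finite abelian extension. There are $\sigma\neq1$ in $G=\Gal(L/\QQ_p)$ and $q\in\{1,p\}$ such that $\dist_p(\sigma a,a^q)\leq p^{-1/p}$ for all $a\in L$.
\end{lemma}

\begin{proof}
Replacing $a$ by $1/a$ if necessary, we need only consider $|a|\leq1$. If $L$ is unramified, take the Frobenius automorphism and $q=p$. Otherwise let $e$ be the ramification index, and let $t\geq0$ be the largest integer for which the upper ramification group $G^t$ is nontrivial. By local class field theory, $G^t$ is a quotient of the $t$th graded piece of the unit filtration of $\QQ_p$, so it has order at most $p$. Its lower index is $i=\int_0^t(G^0:G^s)\,ds$. By the Hasse--Arf theorem, $G^s=G^t$ for $t-1<s\leq t$, so that $i+1\geq(G^0:G^t)\geq e/p$. Any $\sigma\neq1$ in $G^t$ therefore satisfies $|\sigma a-a|\leq p^{-(i+1)/e}\leq p^{-1/p}$.
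\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:values}(b)]
Suppose again that there are distinct $y^{(n)}\in S$ which are values at points $f^{(n)}\in U_{1/n}$, so that $f$ is small. The group $\Gamma$ of sequences in $G_K$ acts on $\Omega$, preserving $\Qbar$ and the set of small points. Let $\Gamma_0$ be the normal subgroup of sequences in $\Gal(\Qbar/\Kab)$.

By Theorem~\ref{th:indep}, two points of the orbit $\Gamma f$ are linked if and only if each is algebraic over the field that the other generates over $\Qbar$. So being linked is a $\Gamma$-invariant equivalence relation on $\Gamma f$, with classes of size at most $M$. If $\sigma y=\sigma'y$, then $\sigma f$ and $\sigma'f$ have a common transcendental value, and are linked by the same theorem. As $\Gamma_0y$ has at most $B$ elements, the $\Gamma_0$-orbit of the class of $f$ consists of at most $B$ classes. Let $\Sigma$ be their union, a finite set. Since $\Gamma_0$ is normal, each $\sigma\Sigma$ with $\sigma\in\Gamma$ is equal to $\Sigma$ or disjoint from it.

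Choose $u\in\QQ[\Md]$ with $u(f)$ transcendental. By Newton's identities, some power sum $z=\sum_{g\in\Sigma}u(g)^j$ is transcendental. It is fixed by $\Gamma_0$, so $z^{(n)}\in\Kab$ for almost all $n$. By Theorem~\ref{th:known}(c), the heights $h(z^{(n)})$ are bounded by a constant $C$ for almost all $n$.

Let $\xi$ be a concatenation of critical lists of the members of $\Sigma$, and let $X$ be a model of $\xi$. Let $K'\supseteq K(\sqrt{-1})$ be a number field over which $X$, its marked points, and the regular function $z$ are defined. Let $Z_n$ be the set of conjugates of $z^{(n)}$ over $K'$, and let $G_n$ be the abelian group $\Gal(K'(z^{(n)})/K')$. By Northcott's theorem, $|Z_n|\to\infty$.

Take any $\sigma_n\neq1$ in $G_n$, and lift these elements to $G_{K'}$. Then $\sigma z\neq z$, so $\sigma\Sigma$ is disjoint from $\Sigma$. Theorem~\ref{th:indep}, applied to representatives of the classes in $\Sigma\cup\sigma\Sigma$, shows that $(\xi,\sigma\xi)$ has transcendence degree $2\dim X$. In other words, $X\times X$ is a model of $(\xi,\sigma\xi)$. Lemmas~\ref{lem:nonzero} and~\ref{lem:equi}(a) now give the following.
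\begin{enumerate}
\item[($*$)] At each place of $K'$, the limiting distribution of the pairs $(a,\sigma_na)$, for $a\in Z_n$, does not depend on the choice of the $\sigma_n\neq1$.
\end{enumerate}

For each finite place $v$ of $K'$, fix an extension to $\Qbar$, and set
\[e_v=\lim_n\frac1{|Z_n|^2}\sum_{a\neq b\in Z_n}-\log\dist_v(a,b)\geq0.\]
Since $\dist_v\leq2$ at archimedean places, the product formula for $\prod_{a\neq b}(a-b)$ gives
\begin{equation}\label{eq:energy}
\sum_{v\text{ finite}}\frac{[K'_v:\QQ_v]}{[K':\QQ]}\,e_v\leq2C+\log2.
\end{equation}
We claim that $e_v\geq(\log p)/(p+1)$ whenever $K'_v=\QQ_p$. This will contradict \eqref{eq:energy}, because $\sum(\log p)/(p+1)$ diverges over the primes that split completely in $K'$.

If $v$ splits completely in $K'(z^{(n)})$ for almost all $n$, then $Z_n$ is distributed among the $p+1$ residue classes of $\PP^1(\QQ_p)$. A proportion at least $1/(p+1)$ of all pairs then have $\dist_v(a,b)\leq1/p$, and the claim follows.

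Otherwise, Lemma~\ref{lem:cong} provides $q\in\{1,p\}$ and, for almost all $n$, an element $\sigma_n\neq1$ of $G_n$ with $\dist_v(\sigma_na,a^q)\leq\rho:=p^{-1/p}$ for all $a\in Z_n$. The function
\[\chi(a,b)=\max\{\dist_v(b,a^q)-\rho,\,0\}\]
extends continuously to the Berkovich space of $\PP^1\times\PP^1$, and it vanishes at every pair $(a,\sigma_na)$. Apply ($*$) with the nontrivial elements of $G_n$ that maximize the average of $\chi$. We find that the average of $\chi$ over all of $Z_n\times Z_n$ tends to $0$. Hence, for any $\rho'>\rho$, there are $a_n\in Z_n$ such that a proportion tending to $1$ of the elements of $Z_n$ lie within distance $\rho'$ of $a_n^q$. By the ultrametric inequality, $e_v\geq-\log\rho'$. Thus $e_v\geq(\log p)/p$, which proves the claim.
\end{proof}

\section{Sharpness of Theorems~\ref{th:main}--\ref{th:values}}\label{sec:sharp}

The exceptional sets in Theorems~\ref{th:main}(b) and~\ref{th:fibres} are needed, and they need not reduce to $\{0\}$. Every PCF polynomial has a fixed point of multiplier $0$. The Newton map of a cubic polynomial with distinct roots has a fixed point of multiplier $3/2$ at infinity, and infinitely many classes of such maps are PCF \cite{tannewton}. So for $d=3$ and $n=1$, the set $E$ of Theorem~\ref{th:fibres} must contain both $0$ and $3/2$, and so must $E_{3,1}$.

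Intertwining cannot be replaced by conjugacy in Theorem~\ref{th:fibres}. The maps $A_1\circ A_2$ and $A_2\circ A_1$ have the same multipliers, and one is PCF if and only if the other is. For example, take $z^6+c$ and $(z^2+c)^3$, where $c\neq0$ is a PCF parameter for the first family. These maps are not conjugate, since they have different numbers of distinct critical points.

The number $\epsilon$ in Theorem~\ref{th:values} and Corollary~\ref{cor:gap} cannot be arbitrary. As $\zeta$ ranges over the roots of unity, the polynomials $z^d+\zeta+\zeta^{-1}$ give infinitely many classes of bounded critical height over $\Qtr\cap\QQ^{\mathrm{ab}}$.

Finally, the proofs above are not effective. They determine neither $\epsilon$ nor the sets $E_{d,n}$. They also leave open whether $\Kab$ can be replaced by the maximal solvable extension of $K$.

\end{document}
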